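\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\DD}{\mathbb{D}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\OO}{\mathbb{O}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\KU}{\mathit{KU}}
\newcommand{\ku}{\mathit{ku}}
\newcommand{\KK}{\mathit{KK}}
\newcommand{\lay}[1]{\langle #1\rangle}
\DeclareMathOperator{\hhom}{\mathsf{hom}}
\DeclareMathOperator{\cone}{\mathsf{C}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Prim}{Prim}

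\begin{document}

\title[Purely infinite $C^*$-algebras of real rank zero]{Stable derivators and the classification of purely infinite $C^*$-algebras of real rank zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the separable, nuclear, purely infinite $C^*$-algebras of real rank zero whose ideals satisfy the UCT, with no restriction on the primitive ideal space. The invariant is the coherent diagram of the $K$-theory spectra of the ideals, truncated to the degrees $0$, $1$, and $2$. If there are only finitely many ideals, or if all subquotients have free $K_1$-groups, it reduces to the diagrams $K_0$ and $K_1$ together with one class in $\Ext^2(K_0,K_1)$. This covers all purely infinite graph algebras. We also determine the range of the invariant over finite spaces, prove the conjecture of Eilers, Restorff, and Ruiz for purely infinite graph algebras with finitely many ideals, and show that no finite refinement of filtered $K$-theory with coefficients is complete in real rank zero.
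\end{abstract}

\maketitle
\setcounter{section}{-1}
\tableofcontents

\section{Introduction and plan}

By a theorem of Kirchberg \cite{Kir00,Gab24}, two separable, nuclear, stable, $\mathcal{O}_\infty$-absorbing $C^*$-algebras with primitive ideal space $X$ are isomorphic over $X$ as soon as they are $\KK(X)$-equivalent. If $X$ is a point and the algebras satisfy the universal coefficient theorem (UCT), this is a classification by $K$-theory. For other spaces one still has to find a $K$-theoretic invariant which detects $\KK(X)$-equivalence. The basic case of this problem is that of algebras of real rank zero. It includes the Cuntz--Krieger algebras with finitely many ideals and all purely infinite graph algebras.

The problem has been solved under various additional hypotheses. Filtered $K$-theory is a complete invariant if there is one non-trivial ideal (R\o rdam \cite{Ror97}), if the ideals form a finite chain (Meyer and Nest \cite{MN12}), and more generally over accordion spaces (Bentmann and K\"ohler \cite{BK11}). It fails for certain spaces with four points \cite{MN12}, even in real rank zero \cite{ARR12}. Bentmann \cite{Ben14} treated arbitrary finite spaces when all boundary maps vanish. Bentmann and Meyer \cite{BM17} classified objects with projective resolutions of length two by means of an obstruction class, and applied this to unique path spaces and to graph algebras with finitely many ideals. Cuntz--Krieger algebras and unital graph algebras were classified by methods from symbolic dynamics \cite{Res06,ERRS21}. Among infinite spaces, the zero-dimensional Hausdorff ones were treated by Dadarlat and Pasnicu \cite{DP05}. To our knowledge, the general case has remained open even for finite $X$.

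Our approach uses the calculus of stable derivators as developed by Groth \cite{Gro13}. Its starting point is that a \emph{coherent} diagram carries more information than its underlying diagram, and that coherent diagrams can be taken apart by Kan extensions and biCartesian squares. The $K$-theory spectra of the ideals of a $C^*$-algebra form a coherent diagram in which all Mayer--Vietoris squares are biCartesian. The main observation is that, in real rank zero, these squares remain biCartesian after passage to connective covers. Over a finite space, extensions by zero then decompose the connective diagram into cells of dimensions $0$, $1$, and $2$. This bound does not depend on the space, so that we can pass to the limit over finite approximations.

The outcome is as follows (Theorem \ref{thm_main}). Let $A$ be separable, nuclear, purely infinite, and of real rank zero, and let its ideals satisfy the UCT. Then $A$ is determined up to stable isomorphism by the coherent diagram $I\mapsto\tau_{[0,2]}K(I)$ on the countable poset of compact ideals. If $A$ has finitely many ideals, or if its subquotients have free $K_1$-groups, then $\tau_{[0,1]}$ suffices. The latter is a chain complex of diagrams of abelian groups, and it amounts to a triple
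$$K_0,\qquad K_1,\qquad \delta\in\Ext^2(K_0,K_1).$$
Over a finite space we determine which complexes occur (Corollary \ref{cor_range}). For a purely infinite graph algebra with an arbitrary ideal lattice the complex can be read off from the adjacency matrix (Corollary \ref{cor_graph}).

We also settle two questions on whether $\delta$ can be dispensed with. If there are finitely many ideals and the $K_1$-groups are free, then reduced filtered $K$-theory is already complete (Theorem \ref{thm_reduced}). This proves the purely infinite case of the conjecture of Eilers, Restorff, and Ruiz \cite{ERR13} that graph algebras with finitely many ideals are classified by ordered filtered $K$-theory. On the other hand, there is a space with ten points over which no finite refinement of filtered $K$-theory, even with coefficients, classifies the algebras of real rank zero (Theorem \ref{thm_counter}).

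Several ingredients are due to others. All the analysis is quoted, mainly from Kirchberg, Gabe, Meyer--Nest, and Dadarlat--Meyer (cf.\ Subsection \ref{subsec_quoted}). The idea of adding a class in $\Ext^2$ to the $K$-groups is that of Bentmann and Meyer, and goes back to Bousfield \cite{Bou85}. Here it is used without any bound on the projective dimension of $K_0$. That diagrams of $K$-theory spectra become algebraic in low homological dimension is a theme of Franke \cite{Fra96}. The description of the bootstrap class over a finite space by such diagrams (Proposition \ref{prop_KK}) is a standard Morita argument, for which we claim no novelty.

In Section \ref{sec_cosheaves} we decompose cosheaves in an arbitrary stable derivator. In Section \ref{sec_covers} we specialize to $K$-theory and compare cosheaves with their truncations. Section \ref{sec_class} contains the classification and the applications to graph algebras. The example with ten points is constructed in Section \ref{sec_counter}.

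Let us point out two limits of these results. If there are infinitely many ideals and the $K_1$-groups are not free, then our invariant is a diagram of truncated module spectra, and the chain complex alone is not complete (Example \ref{ex_third}). Moreover, we determine the range only over finite spaces.

\section{Cosheaves in stable derivators}\label{sec_cosheaves}

\subsection{Basic definitions}

Let $\DD$ be a stable derivator. We use the following facts from \cite{Gro13}. Isomorphisms in $\DD(J)$ are detected pointwise, and Kan extensions are computed by Kan's formula. Kan extensions along fully faithful functors are fully faithful, and the left Kan extension along a cosieve is an extension by zero. The categories $\DD(J)$ are triangulated, and restrictions and Kan extensions are exact. A square with two parallel isomorphisms is biCartesian, and parallel arrows in a biCartesian square have isomorphic cones.

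For an element $j$ of a poset $J$ we write $j_!\colon\DD(e)\to\DD(J)$ for the left adjoint of the evaluation at $j$. Thus $j_!E$ is constant with value $E$ on the cosieve generated by $j$ and vanishes elsewhere.

Let $X$ be a finite poset. We regard it as a $T_0$-space whose open sets are the sieves, i.e., the subsets which are closed downwards. Every finite $T_0$-space arises in this way. Let $\OO=\OO(X)$ be the lattice of open sets, and put
$$U_x=\{y\mid y\leq x\},\qquad \partial U_x=\{y\mid y<x\}.$$
The functor $\iota\colon X\to\OO$, $x\mapsto U_x$, is fully faithful.

\begin{definition}
An object $M\in\DD(\OO)$ is a \emph{cosheaf} if $M(\emptyset)\cong0$ and if, for all $U,V\in\OO$, the square with vertices $M(U\cap V)$, $M(U)$, $M(V)$, $M(U\cup V)$ is biCartesian. The \emph{layers} of $M$ are the cones
$$M\lay{x}=\cone\big(M(\partial U_x)\to M(U_x)\big),\qquad x\in X.$$
\end{definition}

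The cosheaves form a triangulated subcategory of $\DD(\OO)$, and the layers are exact functors.

\begin{example}\label{ex_induced}
The diagram $(U_x)_!E$ has value $E$ at $U$ if $x\in U$ and vanishes otherwise. Each of the above squares has two parallel isomorphisms, so this is a cosheaf. Its layer at $x$ is $E$ and its other layers vanish.
\end{example}

\subsection{The decomposition into layers}

\begin{proposition}\label{prop_layers}
Let $\DD$ be a stable derivator and let $M\in\DD(\OO)$ be a cosheaf.\\
{\rm i)} For open sets $U\subseteq V$, the cone of $M(U)\to M(V)$ is an iterated extension of the layers $M\lay{x}$, $x\in V-U$.\\
{\rm ii)} The object $M$ is an iterated extension of the objects $(U_x)_!M\lay{x}$, $x\in X$.\\
{\rm iii)} The functor $\iota_!$ is an equivalence from $\DD(X)$ to the category of cosheaves.
\end{proposition}

\begin{proof}
i) If $x$ is maximal in $V$, then $V=(V-x)\cup U_x$ and $(V-x)\cap U_x=\partial U_x$. Hence the cone of $M(V-x)\to M(V)$ is $M\lay{x}$. The claim follows by induction from the octahedron axiom. In particular, a cosheaf with vanishing layers is zero.

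ii) We use induction on the number of non-zero layers. Let $x$ be minimal with $M\lay{x}\not\cong0$. By i) we have $M(\partial U_x)\cong0$, and hence $M(U_x)\cong M\lay{x}$. The adjunction counit therefore gives a distinguished triangle
\begin{equation}\label{eq_peel}
(U_x)_!M\lay{x}\longrightarrow M\longrightarrow M'\longrightarrow\Sigma(U_x)_!M\lay{x}
\end{equation}
whose first map is an isomorphism on the layers at $x$. By Example \ref{ex_induced}, $M'$ is a cosheaf with $M'\lay{x}\cong0$ and $M'\lay{y}\cong M\lay{y}$ for $y\neq x$.

iii) The functor $\iota_!$ is exact and fully faithful, and $\iota_!x_!\cong(U_x)_!$. By ii), its essential image contains all cosheaves. Conversely, let $x$ be minimal in the support of $N\in\DD(X)$. The cone of $x_!N_x\to N$ vanishes at $x$ and agrees with $N$ at all $y\not\geq x$. By induction along a linear extension of $X$, the object $N$ is an iterated extension of objects $x_!E$. Hence $\iota_!N$ is a cosheaf.
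\end{proof}

\section{Connective covers}\label{sec_covers}

\subsection{Liftable cosheaves}

For a ring spectrum $R$, let $\DD_R$ be the stable derivator of $R$-modules. Thus $\DD_R(J)$ is the homotopy category of $J$-shaped diagrams in the $\infty$-category of $R$-modules. We need the periodic and the connective complex $K$-theory spectra $\KU$ and $\ku$, and the ring spectrum $H\ZZ$. The last one is the cone of the Bott map $\beta\colon\Sigma^2\ku\to\ku$. The category $\DD_\ZZ(J)=\DD_{H\ZZ}(J)$ is the derived category of $J$-shaped diagrams of abelian groups.

The category $\DD_{\ku}(J)$ carries the pointwise t-structure. For $M\in\DD_{\KU}(J)$ we put
$$\widetilde M=\tau_{\geq0}M,\qquad \bT(M)=\tau_{[0,2]}M\in\DD_{\ku}(J),\qquad \bC(M)=H\ZZ\otimes_{\ku}\widetilde M\in\DD_\ZZ(J).$$
By Bott periodicity we have $\KU\otimes_{\ku}\widetilde M\cong M$, and the unit $\widetilde M\to\bC(M)$ identifies the underlying diagram of $\ku$-modules of $\bC(M)$ with $\tau_{[0,1]}M$. So $\bC(M)$ is a complex whose homology consists of $\pi_0M$ and $\pi_1M$.

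The functor $\tau_{\geq 0}$ is not exact. However, it preserves a cofiber sequence $E\to F\to G$ if $\pi_{-1}E\to\pi_{-1}F$ is injective or, equivalently, if $\pi_0F\to\pi_0G$ is surjective. This motivates the next definition. For the rest of the section, $X$ is a finite poset.

\begin{definition}
A cosheaf $M\in\DD_{\KU}(\OO)$ is \emph{liftable} if $\pi_1M(U)\to\pi_1M(V)$ is injective for all open sets $U\subseteq V$.
\end{definition}

By periodicity we may replace $\pi_1$ by $\pi_{-1}$. The name is taken from the $K_0$-liftable $C^*$-algebras of \cite{PR07}.

\begin{lemma}\label{lemma_cells}
Let $M$ be a liftable cosheaf and let $Z\in\DD_{\ku}(\OO)$.\\
{\rm i)} The diagram $\widetilde M$ is a cosheaf with layers $\tau_{\geq0}(M\lay{x})$.\\
{\rm ii)} If $\pi_iZ=0$ for $i\leq2$, then $\hhom(\widetilde M,Z)=0$.\\
{\rm iii)} If all groups $\pi_1M\lay{x}$ are free and $\pi_iZ=0$ for $i\leq1$, then $\hhom(\widetilde M,Z)=0$.
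\end{lemma}

\begin{proof}
i) In both cofiber sequences
$$M(U\cap V)\to M(U)\oplus M(V)\to M(U\cup V),\qquad M(\partial U_x)\to M(U_x)\to M\lay{x}$$
the first map is injective on $\pi_{-1}$. So both are preserved by $\tau_{\geq0}$.

ii), iii) By i) and Proposition \ref{prop_layers}, the object $\widetilde M$ is an iterated extension of objects $(U_x)_!\widetilde E$ with $E=M\lay{x}$. It is therefore enough to show that $\hhom(\widetilde E,Z(U_x))=0$.

For $i=0,1$ choose a free resolution $0\to R_i\to F_i\to\pi_iE\to0$, and let $E_i$ be the cone of the corresponding map $\Sigma^i\ku\otimes R_i\to\Sigma^i\ku\otimes F_i$ of free modules. There is a map $E_i\to\widetilde E$ which is an isomorphism on $\pi_i$, and hence on $\pi_{i+2k}$ for all $k\geq0$. The other homotopy groups of $E_i$ vanish. Thus $\widetilde E\cong E_0\oplus E_1$ is built from free modules on generators of degrees $0$, $1$, and $2$. If $\pi_1E$ is free, we take $R_1=0$, and the degree $2$ does not occur. Both claims follow.
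\end{proof}

\subsection{The comparison with chain complexes}

\begin{theorem}\label{thm_trunc}
Let $M,N\in\DD_{\KU}(\OO)$, and let $M$ be a liftable cosheaf.\\
{\rm i)} The map $\hhom(M,N)\to\hhom(\bT(M),\bT(N))$ is bijective.\\
{\rm ii)} The map $\hhom(M,N)\to\hhom(\bC(M),\bC(N))$ is surjective. It is bijective if all groups $\pi_1M\lay{x}$ are free.
\end{theorem}

\begin{proof}
The adjunctions for change of rings and for truncation give
\begin{align*}
\hhom_{\KU}(M,N)&\cong\hhom_{\ku}(\widetilde M,\widetilde N),\\
\hhom_{\ku}(\bT(M),\bT(N))&\cong\hhom_{\ku}(\widetilde M,\tau_{[0,2]}N),\\
\hhom_{\ZZ}(\bC(M),\bC(N))&\cong\hhom_{\ku}(\widetilde M,\tau_{[0,1]}N).
\end{align*}
Under these identifications, the two maps in question are the cases $k=2$ and $k=1$ of the middle map in the exact sequence
$$\hhom(\widetilde M,\tau_{\geq k+1}N)\to\hhom(\widetilde M,\widetilde N)\to\hhom(\widetilde M,\tau_{[0,k]}N)\to\hhom(\widetilde M,\Sigma\tau_{\geq k+1}N).$$
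By Lemma \ref{lemma_cells}, the last group vanishes in both cases. The first group vanishes for $k=2$, and for $k=1$ under the freeness assumption.
\end{proof}

\begin{proposition}\label{prop_range}
The functor $\bC$ induces a bijection between the isomorphism classes of liftable cosheaves and the isomorphism classes of cosheaves in $\DD_\ZZ(\OO)$ whose layers have homology only in degrees $0$ and $1$.
\end{proposition}

\begin{proof}
By Lemma \ref{lemma_cells}, the complex $\bC(M)$ is a cosheaf with layers $\bC(M\lay{x})$. An isomorphism $\bC(M)\to\bC(N)$ lifts to a map $M\to N$ by Theorem \ref{thm_trunc}. The lift is bijective on homotopy groups and hence invertible. This proves injectivity.

For surjectivity, let $C$ be a cosheaf as in the statement. We use induction on the number of non-zero layers and the triangle \eqref{eq_peel} for $C$. We may write $C'=\bC(M')$ with $M'$ liftable. We may also write $C\lay{x}=\bC(E)$ for a $\KU$-module $E$, since a complex of abelian groups is determined by its homology. The last map of the triangle is adjoint to a map $\widetilde{M'}\to\Sigma(U_x)_!\tau_{[0,1]}E$. The obstruction to lifting it to $\Sigma(U_x)_!\widetilde E$ lies in $\hhom(\widetilde{M'},\Sigma^2(U_x)_!\tau_{\geq2}E)$, which vanishes by Lemma \ref{lemma_cells}. The fiber $W$ of a lift is a connective cosheaf with $H\ZZ\otimes_{\ku}W\cong C$.

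For $U\subseteq V$ let $Z$ be the cone of $W(U)\to W(V)$. By Proposition \ref{prop_layers}, the cone $H\ZZ\otimes_{\ku}Z$ of the Bott map on $Z$ has homology only in degrees $0$ and $1$. So $\beta\colon\pi_iZ\to\pi_{i+2}Z$ is bijective for $i\geq0$, which means that $Z$ is the connective cover of $\KU\otimes_{\ku}Z$. Put $M=\KU\otimes_{\ku}W$. The case $U=\emptyset$ shows that $\widetilde M\cong W$, and hence $\bC(M)\cong C$. Finally, $\pi_0W(V)\to\pi_0Z$ is surjective because $W(U)$ is connective. Thus $M$ is liftable.
\end{proof}

\section{The classification}\label{sec_class}

\subsection{\texorpdfstring{$C^*$}{C*}-algebras over topological spaces}\label{subsec_quoted}

All $C^*$-algebras are separable, and ideals are closed and two-sided. A $C^*$-algebra \emph{over} a space $X$ comes with a continuous map $\Prim(A)\to X$. It is \emph{tight} if this map is a homeomorphism. An open set $U\subseteq X$ determines an ideal $A(U)$. For finite $X$ we write $A\lay{x}=A(U_x)/A(\partial U_x)$.

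We will use the following known results.

\smallskip\noindent
(C1) \cite{MN09} Let $X$ be a finite $T_0$-space. The category $\KK(X)$ is the target of the universal split exact, $C^*$-stable, homotopy invariant functor on $C^*$-algebras over $X$. It is triangulated by the mapping cone triangles, and countable direct sums are coproducts. If $i_xD$ denotes the algebra $D$ placed over the point $x$, then $\KK(X;i_xD,B)\cong\KK(D,B(U_x))$. The \emph{bootstrap class} $\mathcal{B}(X)$ is the localizing subcategory generated by the $i_x\mathbb{C}$. A nuclear algebra $A$ over $X$ belongs to it if and only if all $A(U)$ satisfy the UCT. Every object of $\mathcal{B}(X)$ is isomorphic to a tight, stable, nuclear, $\mathcal{O}_\infty$-absorbing algebra.

\smallskip\noindent
(C2) \cite[Section 3]{DM12} Let $V_1,V_2,\dots$ be a basis of the topology of $X$, and let $X_n$ be the finite $T_0$-quotient of $X$ whose topology is generated by $V_1,\dots,V_n$. For $C^*$-algebras $A,B$ over $X$, the map $E(X;A,B)\to\lim_nE(X_n;A,B)$ is surjective. An element of $E(X;A,B)$ is invertible if its image in $E(A(U),B(U))$ is invertible for every open set $U$.

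\smallskip\noindent
(C3) Let $A$ and $B$ be nuclear and tight over $X$. Then the natural map $\KK(X;A,B)\to E(X;A,B)$ is bijective \cite{Gab22}. If both algebras are stable and $\mathcal{O}_\infty$-absorbing, every invertible element is induced by an isomorphism over $X$. The same holds for unital $\mathcal{O}_\infty$-absorbing algebras and elements which preserve the class of the unit \cite{Kir00,Gab24}.

\smallskip\noindent
(C4) A purely infinite algebra $A$ has real rank zero if and only if $\Prim(A)$ has a basis of compact open sets and $K_0(J)\to K_0(J/I)$ is surjective for all ideals $I\subseteq J$ \cite{PR07}. If such an algebra is nuclear, then it absorbs $\mathcal{O}_\infty$ \cite{KR02}.

\smallskip
Moreover, $K$-theory refines to a functor $K$ from $C^*$-algebras to the $\infty$-category of $\KU$-modules which sends extensions to cofiber sequences (cf.\ \cite{LN18}). For an algebra $A$ over $X$ we thus obtain a coherent diagram
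$$\bK(A)\in\DD_{\KU}(\OO(X)),\qquad U\mapsto K(A(U)).$$
For finite $X$ it is a cosheaf with layers $K(A\lay{x})$, because $A(U)/A(U\cap V)\cong A(U\cup V)/A(V)$.

\begin{proposition}\label{prop_KK}
For a finite $T_0$-space $X$, the functor $\bK$ induces an equivalence from $\mathcal{B}(X)$ to the category of cosheaves in $\DD_{\KU}(\OO(X))$ with countable homotopy groups. It is compatible with cones and with passage to quotient spaces of $X$.
\end{proposition}

\begin{proof}
Since isomorphisms are detected pointwise, $\bK$ is split exact, $C^*$-stable, and homotopy invariant, and it preserves countable sums. By (C1) it extends uniquely to $\KK(X)$. The uniqueness gives the compatibility with quotient spaces. The mapping cone of $f\colon A\to A'$ is the kernel of a surjection from the mapping cylinder onto $A'$, so $\bK$ sends it to the fiber of $\bK(f)$.

Hence, for fixed $B$, the map $\KK(X;A,B)\to\hhom(\bK(A),\bK(B))$ is a transformation between cohomological functors of $A$ which send countable sums to products. We have $\bK(i_xD)\cong(U_x)_!K(D)$. For $D=\mathbb{C}$ and $D=C_0(\mathbb{R})$, the transformation at $A=i_xD$ is therefore the identity of $K_0(B(U_x))$ and of $K_1(B(U_x))$ respectively. So it is bijective for all $A\in\mathcal{B}(X)$.

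It follows that the essential image is closed under shifts, cones, and countable sums, and it contains the $(U_x)_!\KU$. A $\KU$-module with countable homotopy groups is the cone of a map between free modules of countable rank. Proposition \ref{prop_layers} now gives the essential surjectivity.
\end{proof}

\subsection{The invariant and its completeness}

\begin{definition}
A $C^*$-algebra is \emph{admissible} if it is separable, nuclear, purely infinite, and of real rank zero, and if all its ideals satisfy the UCT. For an admissible algebra $A$, let $S(A)$ be the poset of \emph{compact ideals}, i.e., of the ideals generated by finitely many projections. We denote by
$$\bT(A)\in\DD_{\ku}(S(A))\qquad\text{and}\qquad\bC(A)\in\DD_\ZZ(S(A))$$
the results of applying $\bT$ and $\bC$ to the coherent diagram $I\mapsto K(I)$.
\end{definition}

The poset $S(A)$ is countable and corresponds to the compact open subsets of $\Prim(A)$. Both objects are invariants of $A$ up to stable isomorphism. The complex $\bC(A)$ sits in a distinguished triangle
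$$\Sigma K_1^A\longrightarrow\bC(A)\longrightarrow K_0^A\stackrel{\delta_A}{\longrightarrow}\Sigma^2K_1^A,$$
where $K_i^A$ is the diagram of abelian groups $I\mapsto K_i(I)$ on $S(A)$. This defines a class $\delta_A\in\Ext^2(K_0^A,K_1^A)$.

\begin{theorem}\label{thm_main}
Let $A$ and $B$ be stable admissible algebras, and let us identify $S(A)$ and $S(B)$ by means of an order isomorphism $\psi$. Let $f$ be one of the following:\\
{\rm i)} an isomorphism $\bT(A)\to\bT(B)$,\\
{\rm ii)} an isomorphism $\bC(A)\to\bC(B)$, where $K_1(J/I)$ is free for all ideals $I\subseteq J$ of $A$,\\
{\rm iii)} an isomorphism $\bC(A)\to\bC(B)$, where $A$ has finitely many ideals.\\
Then there is an isomorphism $A\to B$ which induces $\psi$ and which agrees with $f$ on the $K$-groups of all compact ideals. The same holds for unital admissible algebras if $f$ preserves the class of the unit.
\end{theorem}

\begin{proof}
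Put $S=S(A)$. The ideals of $A$ correspond to the directed sieves in $S$, and the lattice of ideals of a separable algebra determines its primitive ideal space. By means of $\psi$ we can thus regard both algebras as tight over the same space $X$.

Let $\sigma\colon S\to\OO(X)$ be the inclusion. Every ideal is the closure of the directed union of the compact ideals which it contains. Since $K$-theory is continuous, Kan's formula shows that $\sigma_!\bT(A)\cong\bT(\bK(A))$ and $\sigma_!\bC(A)\cong\bC(\bK(A))$, and similarly for $B$. So $f$ extends to an isomorphism $\sigma_!f$ of diagrams on $\OO(X)$.

Enumerate $S$ as $V_1,V_2,\dots$ and form the spaces $X_n$ of (C2). Let $f_n$ be the restriction of $\sigma_!f$ to $\OO(X_n)\subseteq\OO(X)$. Over $X_n$, both algebras lie in $\mathcal{B}(X_n)$ by (C1), and $\bK(A)$ is liftable by (C4). By Theorem \ref{thm_trunc} and Proposition \ref{prop_KK}, the map $f_n$ is induced by an element $\alpha_n\in\KK(X_n;A,B)$. In the cases i) and ii) this element is unique, so that $\alpha_{n+1}$ is mapped to $\alpha_n$. In case iii) we have $X_n=X$ for large $n$; we choose one element over $X$ and let the $\alpha_n$ be its images.

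By (C2) there is an $\alpha\in E(X;A,B)$ which has the same image as $\alpha_n$ in each $E(X_n;A,B)$. It agrees with $f$ on $K_*(A(U))$ for every compact open set $U$. By continuity it is bijective on $K_*(A(U))$ for every open set $U$. The ideals are nuclear and satisfy the UCT, so the image of $\alpha$ in $E(A(U),B(U))$ is invertible. By (C2), $\alpha$ is invertible. Both algebras absorb $\mathcal{O}_\infty$ by (C4), and we conclude by (C3).
\end{proof}

\begin{corollary}
Let $A$ and $B$ be admissible, and assume that $A$ has finitely many ideals or that all its subquotients have free $K_1$-groups. Then $A$ and $B$ are stably isomorphic if and only if there are an order isomorphism $S(A)\cong S(B)$ and isomorphisms $K_0^A\cong K_0^B$ and $K_1^A\cong K_1^B$ which carry $\delta_A$ to $\delta_B$.
\end{corollary}

\begin{proof}
Such isomorphisms extend to an isomorphism of the triangles defining $\delta_A$ and $\delta_B$, so Theorem \ref{thm_main} applies. The converse is clear.
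\end{proof}

\begin{corollary}\label{cor_range}
Let $X$ be a finite $T_0$-space. The assignment $A\mapsto\bC(A)$ is a bijection from the isomorphism classes of tight, stable, admissible algebras over $X$ to the isomorphism classes of cosheaves in $\DD_\ZZ(\OO(X))$ whose layers have countable homology concentrated in degrees $0$ and $1$.
\end{corollary}

\begin{proof}
Injectivity is Theorem \ref{thm_main}. By Propositions \ref{prop_range} and \ref{prop_KK} and by (C1), each such cosheaf comes from a tight, stable, nuclear, $\mathcal{O}_\infty$-absorbing algebra $A\in\mathcal{B}(X)$ for which $\bK(A)$ is liftable. This algebra has real rank zero by (C4).
\end{proof}

By Proposition \ref{prop_layers}, these cosheaves can equally be seen as objects of the derived category of the integral incidence algebra of $X$.

Over infinite spaces the degree $2$ in $\bT(A)$ cannot be omitted. The following example is in the spirit of \cite{DE99}.

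\begin{example}\label{ex_third}
Let $D$ and $D'$ be the stable UCT Kirchberg algebras with $K$-groups $(0,\ZZ/2)$ and $(\ZZ,0)$ respectively. Represent the zero and the non-zero element of $\KK(D,D')\cong\Ext(\ZZ/2,\ZZ)$ by embeddings $\psi_0$ and $\psi_1$. Let $A_i$ be the inductive limit of the algebras $(D')^k\oplus D$ along the maps
$$(d_1,\dots,d_k,d)\mapsto(d_1,\dots,d_k,\psi_i(d),d).$$
Both limits are admissible with primitive ideal space $\mathbb{N}\cup\{\infty\}$. In both cases $K_0(A_i(U))$ is free on $U\cap\mathbb{N}$, while $K_1(A_i(U))$ is $\ZZ/2$ if $\infty\in U$ and zero otherwise. The diagram $K_0$ is projective, so $\delta=0$ and $\bC(A_0)\cong\bC(A_1)$.

However, $\psi_1$ is non-zero on $K_0(-;\ZZ/2)$. Hence $K_0(A_1;\ZZ/2)$ contains an element with non-zero image in infinitely many simple direct summands of $A_1$. There is no such element for $A_0$, so the two algebras are not stably isomorphic.
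\end{example}

\subsection{Graph algebras}

Every countable graph algebra is stably isomorphic to the algebra of a row-finite graph without sinks \cite{DT05}. Let $E$ be such a graph, and assume that $C^*(E)$ is purely infinite. Then $E$ satisfies Condition (K) and $C^*(E)$ has real rank zero \cite{HS03}. Its ideals $I_H$ correspond to the saturated hereditary sets $H$ of vertices, and its subquotients are Morita equivalent to graph algebras \cite{BPRS00}. So $C^*(E)$ is admissible and all its subquotients have free $K_1$-groups. Let us write
$$d_E\colon\ZZ E^0\to\ZZ E^0,\qquad v\mapsto v-\sum_{s(e)=v}r(e),$$
and regard this as a complex in degrees $1$ and $0$, filtered by the subcomplexes $\ZZ H\to\ZZ H$.

\begin{corollary}\label{cor_graph}
Let $E$ and $F$ be countable row-finite graphs without sinks whose $C^*$-algebras are purely infinite. Then $C^*(E)$ and $C^*(F)$ are stably isomorphic if and only if, for some isomorphism of the lattices of saturated hereditary sets, the complexes $d_E$ and $d_F$ are homotopy equivalent through maps and homotopies which respect the filtrations.
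\end{corollary}

\begin{proof}
Let $E_H$ be the subgraph consisting of $H$ and the edges starting in $H$. The inclusion $C^*(E_H)\to I_H$ is that of a full corner \cite{BPRS00}. Consider the Toeplitz extension
$$0\to J_H\to\mathcal{T}(E_H)\to C^*(E_H)\to0.$$
Both constructions are functorial in $H$. The first two terms of the extension have vanishing $K_1$. Their $K_0$-groups are free on the gap projections and on the vertex projections respectively, and the map between these groups is $d_E$ (cf.\ \cite{Kat04}). Since $K_1(J_H)=0$, the functor $\bC$ preserves the associated cofiber sequence. So $\bC(C^*(E))$ is the complex $H\mapsto(d_E\colon\ZZ H\to\ZZ H)$.

The diagram $H\mapsto\ZZ H$ is the sum of the representable diagrams at the ideals generated by single vertices, and is therefore projective. Hence isomorphisms in the derived category are given by filtered homotopy equivalences. Now apply Theorem \ref{thm_main} ii).
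\end{proof}

Over a finite space $X$ one can do with less. The \emph{reduced filtered $K$-theory} of $A$ \cite{Res06,ABK14} consists of the groups and maps
$$K_1(A\lay{x})\to K_0(A(\partial U_x))\to K_0(A(U_x)),\qquad K_0(A(U_y))\to K_0(A(\partial U_x)),\qquad y<x.$$

\begin{theorem}\label{thm_reduced}
Let $A$ and $B$ be stable admissible algebras which are tight over a finite space $X$ and whose simple subquotients have free $K_1$-groups. If they have isomorphic reduced filtered $K$-theories, then they are isomorphic over $X$. In particular, filtered $K$-theory classifies the purely infinite graph algebras with finitely many ideals up to stable isomorphism.
\end{theorem}

\begin{proof}
Let $\varphi$ be the given isomorphism. Each layer of $\bC(A)$ is represented by a complex $F_{1,x}\to F_{0,x}$ of free abelian groups. By Proposition \ref{prop_layers}, the object $\bC(A)$ is then represented by a complex of projective diagrams
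$$d\colon P_1\to P_0,\qquad P_i=\bigoplus_x(U_x)_!F_{i,x}.$$
Similarly, let $d'\colon P_1'\to P_0'$ represent $\bC(B)$.

For each $x$, lift the composite $F_{0,x}\to K_0(A(U_x))\to K_0(B(U_x))$ to $P_0'(U_x)$. This defines a map $f_0\colon P_0\to P_0'$. As $\varphi$ commutes with the structure maps, $f_0$ covers $\varphi$ at every $U_x$ and at every $\partial U_x$. In particular $f_0d$ maps $F_{1,x}$ into the image of $d'$ at $U_x$, so $f_0$ extends to a chain map $f$.

We now correct $f$ in degree $1$. The maps $\varphi$ and $H_1(f\lay{x})$ from $K_1(A\lay{x})$ to $K_1(B\lay{x})$ have the same composite with the boundary map to $K_0(B(\partial U_x))$. Since $K_1(A\lay{x})$ is free, their difference $\varphi-H_1(f\lay{x})$ lifts to a map
$$h_x\colon K_1(A\lay{x})\to K_1(B(U_x))=\ker\big(d'\colon P_1'(U_x)\to P_0'(U_x)\big).$$
The group $K_1(A\lay{x})$ is the kernel of a map of free abelian groups, and hence a direct summand of $F_{1,x}$. So $h_x$ extends to $F_{1,x}$. These extensions define a map $h\colon P_1\to P_1'$ with $d'h=0$.

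The chain map $f+h$ induces $\varphi$ on the first homology of each layer. It is also bijective on the zeroth homology of each layer, which is the cokernel of $K_0(A(\partial U_x))\to K_0(A(U_x))$. By Proposition \ref{prop_layers} it is an isomorphism $\bC(A)\to\bC(B)$, and Theorem \ref{thm_main} applies.
\end{proof}

\section{Finite refinements of filtered \texorpdfstring{$K$}{K}-theory}\label{sec_counter}

\subsection{The statement}

Let $X$ be finite. We call an object of $\mathcal{B}(X)$, or of $\DD_{\KU}(X)$, \emph{finite} if all its $K$-groups, respectively homotopy groups, are finitely generated. Let $\Gamma$ be a finite set of morphisms between finite objects of $\mathcal{B}(X)$. Let $\mathcal{G}_\Gamma$ be the full subcategory spanned by the cones of the morphisms $n\gamma$, for $n\in\ZZ$ and $\gamma\in\Gamma$, and by their suspensions. We consider the invariant
$$H_\Gamma(A)=\KK(X;-,A)\colon\mathcal{G}_\Gamma^{\mathrm{op}}\to\mathsf{Ab}.$$

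If $\gamma$ is the identity of $G$, then $H_\Gamma$ contains the theory represented by $G$ with all coefficients $\ZZ/n$. The $K$-groups of the subquotients of $A$ are represented by finite objects \cite{MN12}. Thus, for suitable $\Gamma$, the invariant $H_\Gamma$ contains filtered $K$-theory with coefficients, any finite list of further theories represented by finite objects, and all natural transformations between them.

From now on, $X$ is the poset with the ten elements $b$, $a_1,\dots,a_4$, $c_1,\dots,c_4$, $t$ and the order generated by
$$b<a_i<c_j<t\qquad\text{for }i\neq j.$$

\begin{theorem}\label{thm_counter}
For every $\Gamma$ there are tight, stable, admissible algebras $A$ and $A'$ over $X$ such that $H_\Gamma(A)\cong H_\Gamma(A')$, while $A$ and $A'$ are not isomorphic as $C^*$-algebras.
\end{theorem}

By Propositions \ref{prop_layers} and \ref{prop_KK} we can work in $\DD_{\KU}(X)$. Put $P_x=x_!\KU$, and call a sum of such objects \emph{free}. Maps from a free object $Q$ to any $M$ correspond bijectively to maps $\pi_0Q\to\pi_0M$. Finite objects are built from the $P_x$ by finitely many shifts and cones. So they are compact, and the morphism groups between them are finitely generated. We write $M_\QQ$ for the rationalization of $M$.

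The cone $M$ of a map $Q_1\to Q_0$ of free objects corresponds to a liftable cosheaf. Indeed, for $U\subseteq V$ write $M(V,U)$ for the cone of $M(U)\to M(V)$. Then both maps $\pi_0Q_0(V)\to\pi_0Q_0(V,U)\to\pi_0M(V,U)$ are surjective, and their composite factors through $\pi_0M(V)$.

Following \cite{Chr98}, we call a map a \emph{ghost} if it is sent to zero by $H_\Gamma$. The plan is to find a ghost of infinite order between two such cones and to compose it with a phantom map.

\subsection{A ghost of infinite order}

We use the classical family of four lines in a plane. In $\ZZ[s]^2$ let
$$v_1=(1,0),\qquad v_2=(0,1),\qquad v_3=(1,1),\qquad v_4=(1,s).$$
Let $\mathcal{L}$ be the diagram of abelian groups with value $\ZZ[s]^2$ at $t$, value $\ZZ[s]v_j$ at $c_j$, and value zero elsewhere. The relations among the $v_j$ form a free $\ZZ[s]$-module of rank two. This gives a distinguished triangle
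$$P_t\otimes\ZZ[s]^2\longrightarrow\bigoplus_jP_{c_j}\otimes\ZZ[s]\longrightarrow\bN\longrightarrow\Sigma P_t\otimes\ZZ[s]^2$$
with $\pi_0\bN=\mathcal{L}$ and $\pi_1\bN=0$. We extend multiplication by $s$ on the first two terms to an endomorphism of the triangle. For $\lambda\in\ZZ$ let $N_\lambda$ be the cone of $s-\lambda\colon\bN\to\bN$, and let
$$\epsilon_\lambda\colon N_\lambda\to\Sigma\bN\to\Sigma N_\lambda$$
be the associated Bockstein map.

We have $\pi_1N_\lambda=0$, and $L_\lambda=\pi_0N_\lambda=\mathcal{L}/(s-\lambda)$ has a finitely generated projective resolution of length one. Hence $N_\lambda$ is the cone of a map $Q_1\to Q_0$ of finite free objects.

\begin{lemma}\label{lemma_bockstein}
{\rm i)} The map $\epsilon_\lambda$ has infinite order for every $\lambda$.\\
{\rm ii)} There are $\lambda\in\ZZ$ and $m\geq1$ such that $m\epsilon_\lambda$ is a ghost.
\end{lemma}

\begin{proof}
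i) By the octahedron axiom, the fiber of $\epsilon_\lambda$ is the cone of $(s-\lambda)^2$. If $\epsilon_\lambda$ had finite order, the diagrams $\mathcal{L}/(s-\lambda)^2$ and $L_\lambda\oplus L_\lambda$ would be rationally isomorphic. Each of them consists of a space $V\oplus V$ with its two summands, the diagonal, and the graph of an endomorphism of $V$. Such a diagram determines the endomorphism up to conjugation. In the first case it is a Jordan block of size two and in the second case it is a scalar, which is a contradiction.

ii) Let $G$ be the sum of the sources, targets, and cones of the maps in $\Gamma$ and of their suspensions. By the triangle defining $\bN$, the $\ZZ[s]$-module $\hhom(G,\bN)$ is finitely generated. Choose $\lambda$ such that $s-\lambda$ is injective on $\hhom(G,\bN)\otimes\QQ$. Then $\epsilon_\lambda$ induces zero on $\hhom(G,-)\otimes\QQ$.

Let $\gamma\colon G_0\to G_1$ belong to $\Gamma$. Using the mapping $\KU$-modules $F(-,-)$, define
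$$R\colon\DD_{\KU}(X)\to\DD_{\KU}([1]),\qquad M\mapsto\big(F(G_1,M)\to F(G_0,M)\big).$$
This functor preserves finite objects. Its left adjoint $\Lambda$ sends the canonical map $\kappa\colon1_!\KU\to0_!\KU$ to $\gamma$. Since $\pi_*\KU_\QQ$ is a graded field, every rational object of $\DD_{\KU}([1])$ is a sum of shifts of the rationalizations of the source, the target, and the cone of $\kappa$. By adjunction and by the choice of $\lambda$, the map $R(\epsilon_\lambda)_\QQ$ vanishes on each such summand of $R(N_\lambda)_\QQ$. So it is zero, and $R(\epsilon_\lambda)$ has finite order.

Choose $m$ such that $R(m\epsilon_\lambda)=0$ for all $\gamma\in\Gamma$. The cone of $n\gamma$ is the image under $\Lambda$ of the cone of $n\kappa$. By adjunction, $m\epsilon_\lambda$ is a ghost.
\end{proof}

We fix such $\lambda$ and $m$, drop the index $\lambda$, and specialize the vectors $v_i$ at $s=\lambda$. The target $\Sigma N$ of $\epsilon$ is not liftable, and the five lower points of $X$ serve to repair this.

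The map $\ZZ^2\to\ZZ^4$, $w\mapsto(\det(w,v_i))_i$, is split injective. Its cokernel $\ZZ^4\to\ZZ^2$ defines a map of free objects, and we put
$$B=\cone\Big(\bigoplus_iP_{a_i}\longrightarrow P_b^2\Big).$$
For $x\neq b$, the group $\pi_1B_x$ consists of those $w\in\ZZ^2$ for which $\det(w,v_i)=0$ whenever $a_i\not\leq x$. This is $\ZZ^2$ at $t$, it is $\ZZ v_j$ at $c_j$, and it is zero at $a_i$. Since $\pi_1B_b=0$ as well, we have $\pi_1B\cong L$.

The surjection $\pi_0Q_0\to L$ thus defines a map $\Sigma Q_0\to B$ which vanishes on $\Sigma Q_1$. It extends to a map $u\colon\Sigma N\to B$ which is an isomorphism on $\pi_1$.

\begin{lemma}\label{lemma_ghost}
The map $g=m\,u\,\epsilon\colon N\to B$ is a ghost of infinite order.
\end{lemma}

\begin{proof}
It is a ghost by Lemma \ref{lemma_bockstein}. Let $W$ be the fiber of $u$, and assume that $ku\epsilon=0$. Then $k\epsilon$ factors as $N\to W\to\Sigma N$. The second map is zero on homotopy groups because $u$ is injective on them. So is the first, because $\pi_0W=0$ and $\pi_1N=0$. Hence the first map vanishes on $Q_0$ and factors through $\Sigma Q_1$, while the second annihilates every map out of $\Sigma Q_1$. Thus $k\epsilon=0$, and $k=0$ by Lemma \ref{lemma_bockstein}.
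\end{proof}

\subsection{The two algebras}

\begin{proof}[Proof of Theorem \ref{thm_counter}]
For every finite object $Z$, the homotopy groups of $F(N,Z)$ are finitely generated. The universal coefficient sequence for maps out of the rational Moore spectrum therefore gives a natural isomorphism
$$\hhom(\Sigma^{-1}N_\QQ,Z)\cong\Ext(\QQ,\hhom(N,Z)).$$
Choose a non-zero element of $\Ext(\QQ,\ZZ)$, and let $\phi\colon\Sigma^{-1}N_\QQ\to N$ be its image under $1\mapsto\mathrm{id}_N$. By Lemma \ref{lemma_ghost}, the map $\ZZ\to\hhom(N,B)$, $1\mapsto g$, is injective. Its cokernel is finitely generated, so it remains injective after applying $\Ext(\QQ,-)$. Hence $g\phi\neq0$. We put
$$M=\cone(g\phi),\qquad M'=B\oplus N_\QQ.$$

\emph{Both objects are liftable.} This is clear for $M'$. A map from a rational vector space to a finitely generated group vanishes, so there are exact sequences
$$0\to\pi_1B(U)\to\pi_1M(U)\to\pi_1N_\QQ(U)\to0$$
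which are natural in $U$. Since $B$ and $N_\QQ$ are liftable, so is $M$.

\emph{They have the same invariant.} For the same reason, $\phi$ is a ghost. There is a morphism of triangles from $N\to\cone(\phi)\to N_\QQ$ to $B\to M\to N_\QQ$ whose outer components are $g$ and the identity. Applying $H_\Gamma$, we obtain a morphism of short exact sequences. Its left component is $H_\Gamma(g)=0$. So the middle component descends to a section of $H_\Gamma(M)\to H_\Gamma(N_\QQ)$, and $H_\Gamma(M)\cong H_\Gamma(M')$.

\emph{The object $M$ is not the sum of a finite and a rational object.} Assume that $M\cong B'\oplus Z$ with $B'$ finite and $Z$ rational. The maps $B\to M$ and $M\to B'$ both have rational cones. So the cone of their composite is rational and finite, and hence zero. Thus $B\to M$ is a split monomorphism, which contradicts $g\phi\neq0$.

Both $M$ and $M'$ have countable homotopy groups. By Proposition \ref{prop_KK}, (C1), and (C4) they are realized by tight, stable, admissible algebras $A$ and $A'$. An isomorphism of these $C^*$-algebras would identify $M$ with the restriction of $M'$ along an automorphism of $X$. That restriction is the sum of a finite and a rational object, so no such isomorphism exists.
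\end{proof}

\end{document}
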